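\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Conf}{\operatorname{Conf}}

\title{Milnor fillings and polar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baykur, N\'emethi and Plamenevskaya showed that the Milnor fillings of the link of a normal
surface singularity have bounded topology. We give a short proof, with an explicit bound, that
uses neither gauge theory nor the geometric genus. Every Milnor fiber carries a Lefschetz
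fibration whose critical values are zeros of a resultant, and Rouch\'e's theorem lets us count
these zeros on the singular surface. The same construction shows that every link has finitely
many Milnor fillings up to diffeomorphism, extending their result for sandwiched singularities.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)\subset\CC^N$ be a normal surface singularity and $B$ a small closed ball about the
origin. The link $Y=X\cap\partial B$ has a canonical contact structure $\xi$. A \emph{smoothing}
is a flat one-parameter family $X_t\subset\CC^N$ with $X_0=X$ and with $X_t$ smooth for $t\neq0$.
Its \emph{Milnor fiber} is $X_t\cap B$, for small $t\neq 0$. Following \cite{BNP}, a
\emph{Milnor filling} of $(Y,\xi)$ is a Milnor fiber or the minimal resolution of \emph{any}
normal surface singularity with this link. Thus both the analytic type and the smoothing vary.

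What stays fixed is the weighted dual graph $\Gamma$ of the minimal good resolution, which is
determined by the oriented manifold $Y$ \cite{Neu}. Write $E=\sum E_v$ for the exceptional
divisor and $K$ for the canonical class. By adjunction, the numbers $K\cdot E_v\geq-1$ depend
only on $\Gamma$. Since the intersection form is negative definite, the real cycles that are
negative on every $E_v$ form a nonempty open cone, and their coefficients are positive. We can
therefore fix an integral cycle $Z=\sum a_vE_v$, depending only on $\Gamma$, whose coefficients
$a_v>0$ are \emph{pairwise distinct} and which satisfies
\begin{equation}\label{eq:Z}
-Z\cdot E_v\geq K\cdot E_v+6,\qquad -(Z+E)\cdot E_v\geq K\cdot E_v+6\qquad\text{for all }v.
\end{equation}
Set
\[
r=(K-2Z)\cdot Z .
\]
Our main goal is a simple proof of \cite[Theorem 1.1]{BNP}, in the following explicit form.

\begin{theorem}\label{thm:bounds}
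Every Milnor filling $W$ of $(Y,\xi)$ is connected and satisfies
\[
b_1(W)\leq b_1(Y),\qquad b_2(W)\leq r^2,\qquad b_3(W)=b_4(W)=0 .
\]
In particular, $\chi(W)$, $\sigma(W)$, $b_2^+(W)$ and $b_2^-(W)$ are bounded in terms of the
link alone.
\end{theorem}

The proof in \cite{BNP} combines three results: the formula $b_2^0+b_2^+=2p_g$ of Durfee and
Steenbrink \cite{Dur,Ste}, a topological bound for the geometric genus $p_g$, and Stipsicz's
lower bound for $2\chi+3\sigma$ of Stein fillings \cite{Sti}, which rests on Seiberg--Witten
theory. We use none of them. Instead, we choose a function $f$ on $X$ together with two of its
polar curves. When $X$ is smoothed, every critical point of $f$ lies on both deformed polar
curves, so every critical value is a zero of their resultant. The resultant is a holomorphic
function of one variable, and before the smoothing it vanishes to order exactly $r^2$. The only
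cohomological input is the usual vanishing theorem on a resolution, which \cite{BNP} also needs
in order to bound $p_g$.

Bounded topology does not by itself give finiteness; see \cite{Bay} for contact manifolds with
infinitely many Stein fillings of bounded size. Finiteness of Milnor fillings was proved in
\cite[Theorem 1.2]{BNP} for sandwiched singularities, by means of the deformation theory of
de Jong and van Straten \cite{dJvS}, and was left open there in general. A closer look at one of
our polar curves settles the general case.

\begin{theorem}\label{thm:finite}
The contact link of any normal surface singularity has only finitely many Milnor fillings, up to
orientation-preserving diffeomorphism.
\end{theorem}

Several of our tools come from earlier work. Counting cells of a Milnor fiber with polar curves
goes back to L\^e \cite{Le}. Functions whose divisor is prescribed by $\Gamma$ were constructed by
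Caubel, N\'emethi and Popescu-Pampu \cite{CNP}. The closest precedent is the paper \cite{BFNP} of
Belotto da Silva, Fantini, N\'emethi and Pichon, who bound the multiplicity and the generic polar
curves of $(X,0)$ in terms of $\Gamma$; Lemma~\ref{lem:polar} is a variant of their construction
of base point free systems of $2$-forms. Lefschetz fibrations on Milnor fibers are used, for
example, in \cite{PS,PaSh}. The proof of Theorem~\ref{thm:finite} relies on braid monodromy
\cite{Moi} and on the familiar device of approximating modulo the square of a discriminant, as in
Tougeron's implicit function theorem \cite{Tou}.

\smallskip
\noindent\textit{Organization of the paper:} Section~\ref{sec:bounds} contains the whole proof of
Theorem~\ref{thm:bounds}. Section~\ref{sec:finite} builds on it to prove Theorem~\ref{thm:finite}.

\section{Proof of Theorem~\ref{thm:bounds}}\label{sec:bounds}

Fix a singularity $(X,0)$ with link $Y$. Let $\tilde X$ be the minimal good resolution of a small
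Stein representative, which we shrink when needed. By normality, holomorphic functions on
$\tilde X$ are the same as holomorphic functions on $X$. We recall the vanishing theorem.

\begin{prop}[\cite{Lau}, see also {\cite[Section 6.4]{Nem}}]\label{prop:vanishing}
If $L$ is a line bundle on a resolution of $X$ with canonical class $K$, and $L-K$ has
nonnegative degree on every exceptional curve, then $H^1(L)=0$.
\end{prop}

\subsection{Two polar curves}
The inequalities \eqref{eq:Z} provide all the functions that we need.

\begin{lemma}\label{lem:jets}
Let $L$ be $\OO(-Z)$ or $\OO(-Z-E)$. Then $L$ has a global section with any prescribed $1$-jets
at any two distinct points of $E$.
\end{lemma}

\begin{proof}
Let $\pi$ blow up the two points, and let $A$ be the sum of the two new curves. The difference
between $\pi^*L-2A$ and the new canonical class is $\pi^*(L-K)-3A$. By \eqref{eq:Z}, it has
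nonnegative degree on every exceptional curve. So $H^1(\pi^*L-2A)=0$, and every section of
$\pi^*L$ over the divisor $2A$ extends globally. Apply this to the pullbacks of local sections
with the prescribed jets.
\end{proof}

By Lemma~\ref{lem:jets} and Bertini's theorem on the curves $E_v$, a generic section $f$ of
$\OO(-Z)$ has only simple zeros on $E$, none of them at a double point. Fix such an $f$. As a
function it has a normal crossing divisor
\[
\dv(f)=Z+C,
\]
where $C$ is a union of discs transverse to $E$. Note that $C$ meets every $E_v$, because
$C\cdot E_v=-Z\cdot E_v>0$.

\begin{lemma}\label{lem:polar}
For generic sections $g,h$ of $\OO(-Z-E)$, viewed as functions, we have
\[
\dv(df\wedge dg)=2Z+P,\qquad \dv(df\wedge dh)=2Z+Q,
\]
where $P,Q$ are effective divisors with no component in $E$, and $C,P,Q$ are pairwise disjoint
near $E$.
\end{lemma}

\begin{proof}
Let $p\in E_v$ and $a=a_v$. There are coordinates $(u,w)$ centered at $p$ in which
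$f=u^aw^b$ and every section of $\OO(-Z-E)$ has the form $g=u^{a+1}w^c\gamma$, with $\gamma$
holomorphic. Here $b$ and $c$ are as in the table below. Differentiating gives
\[
df\wedge dg=u^{2a}w^{b+c-1}\Big(\big(ac-(a+1)b\big)\gamma+aw\gamma_w-bu\gamma_u\Big)\,du\wedge dw .
\]
In each case the coefficient of $du\wedge dw$ is the monomial defining $2Z$ times a holomorphic
function $J$, which is a local equation for $P$:
\[
\begin{array}{l|c|c}
\text{position of }p & (b,c) & J(p)\\ \hline
\text{smooth point of }E\cup C & (0,0) & a\,\gamma_w(p)\\
p\in E_v\cap C & (1,0) & -(a+1)\,\gamma(p)\\
p\in E_v\cap E_{v'} & (a_{v'},\,a_{v'}+1) & (a_v-a_{v'})\,\gamma(p)
\end{array}
\]
Since $a_v\neq a_{v'}$, Lemma~\ref{lem:jets} shows that $J(p)$ is always a nonzero linear
functional of $g$. So for generic $g$ the divisor $P$ avoids any given finite subset of $E$.
Choose $g$ so that $P$ avoids $C\cap E$. Then $P$ contains no $E_v$, and $P\cap E$ is finite. Now
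choose $h$ so that $Q$ avoids $(C\cup P)\cap E$.
\end{proof}

A critical point of $f$ outside $E$ would lie on both $P$ and $Q$, so there is none. For small
$x\neq0$, the curve $\{f=x\}$ meets $P$ at the critical points of $g$ on that curve. Their number,
counted with multiplicity, is
\[
P\cdot(Z+C)=P\cdot Z=(K-2Z)\cdot Z=r.
\]
Call them $p_1(x),\dots,p_r(x)$, and define $q_1(x),\dots,q_r(x)\in Q$ in the same way. As
$x\to0$, they approach the disjoint finite sets $P\cap E$ and $Q\cap E$, which avoid $C$. By
Lemma~\ref{lem:jets}, there is a section $k$ of $\OO(-Z)$ such that $k/f$ takes distinct values at
all points of these two sets. The \emph{resultant}
\begin{equation}\label{eq:resultant}
\Phi_0(x)=\prod_{i,j}\big(k(p_i(x))-k(q_j(x))\big)
=x^{r^2}\prod_{i,j}\Big(\frac kf(p_i(x))-\frac kf(q_j(x))\Big)
\end{equation}
is symmetric in the $p_i$ and in the $q_j$, so it is a holomorphic function of $x$. The last
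product has a nonzero limit as $x\to0$. Hence \emph{$\Phi_0$ vanishes at $0$ to order exactly
$r^2$.}

\subsection{Counting critical points}
We now pass to a smoothing.

\begin{prop}\label{prop:lefschetz}
Every Milnor fiber of $(X,0)$ admits a Lefschetz fibration over the disc with at most $r^2$
critical points, whose regular fiber has no closed components.
\end{prop}

\begin{proof}
Extend $f,g,h,k$ holomorphically to a neighborhood of $0$ in $\CC^N$, and regard $C,P,Q$ as curves
in $X$. For each $t\neq0$ and almost every linear form $\ell$, Sard's theorem shows that
$f+t\ell$ has on $X_t$ only nondegenerate critical points, with distinct critical values. So a
single $\ell$ works for a sequence of values $t\to0$. We take $t$ from this sequence and write $f$
for $f+t\ell$, which changes nothing on $X$.

Take a Milnor ball $B$ for $X$ and $C$, in which $C,P,Q$ meet one another only at $0$. Then take a
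closed disc $D\subset\CC$ about $0$ so small that $\Phi_0$ has no zero in $D\setminus\{0\}$, and
that the level curves of $f|_X$ over $D$ meet $\partial B$ transversely and away from $P\cup Q$.
Away from the origin $X_t$ converges smoothly to $X$, so these boundary conditions persist for
small $t$. Put
\[
W=X_t\cap B\cap f^{-1}(D).
\]
With its corners rounded, $W$ is the Milnor fiber. This is the usual passage from a ball to a
tube, as in \cite{Mil}: by the curve selection lemma, the gradients of $|z|$ and $|f|$ on
$X\setminus C$ are never opposite near $0$, so on the closure of $(X_t\cap B)\setminus W$ there is
a vector field increasing both, and its flow shrinks $X_t\cap B$ onto $W$. The map
$f\colon W\to D$ is a Lefschetz fibration. Its fibers are complex curves in $\CC^N$, so they have
no closed components.

Let $P_t$ and $Q_t$ be the divisors of $df\wedge dg$ and $df\wedge dh$ on $W$. They avoid
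$\partial B$. Hence they meet each fiber of $f$ in a compact analytic subset of the open ball,
that is, in a finite set, and so they are finite branched covers of $D$. For $x$ near
$\partial D$ the fibers form a smooth family up to and including $t=0$, and the points of $P_t$
and $Q_t$ over $x$ are the zeros of $dg$ and $dh$ on the fiber. By Hurwitz's theorem, both covers
have degree $r$, counting multiplicities, and their points $p_i(x,t)$ and $q_j(x,t)$ converge to
$p_i(x)$ and $q_j(x)$ as $t\to0$, uniformly for $x\in\partial D$. Therefore
\[
\Phi_t(x)=\prod_{i,j}\big(k(p_i(x,t))-k(q_j(x,t))\big)
\]
is holomorphic on $D$ and converges to $\Phi_0$ uniformly on $\partial D$. By Rouch\'e's theorem,
$\Phi_t$ has $r^2$ zeros in $D$ for small $t$.

A critical point of $f$ on $W$ lies on both $P_t$ and $Q_t$, so its critical value is a zero of
$\Phi_t$. As the critical values are distinct, there are at most $r^2$ critical points.
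\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
A Lefschetz fibration over the disc with fiber $F$ is obtained from $F\times D$ by attaching one
$2$-handle for each critical point \cite[Section 8.2]{GS}. By Proposition~\ref{prop:lefschetz}, a
Milnor fiber $W$ is thus built from $0$-handles, $1$-handles and at most $r^2$ $2$-handles. This
gives $b_2(W)\leq r^2$ and $b_3(W)=b_4(W)=0$. Turning the handles upside down gives
$H_0(W,Y)=H_1(W,Y)=0$, so $W$ is connected and $b_1(W)\leq b_1(Y)$.

The minimal resolution is a blow-down of the plumbing given by $\Gamma$. This plumbing has handles
of index at most $2$, and its $b_2$ is the number of vertices of $\Gamma$. That number is at most
$r=\sum a_v(K-2Z)\cdot E_v$, since each summand is positive by \eqref{eq:Z}. So the same bounds
hold.

Finally, $|\sigma(W)|$ and $b_2^\pm(W)$ are at most $r^2$, and $1-b_1(Y)\leq\chi(W)\leq1+r^2$.
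\end{proof}

\begin{remark}
The constant is far from sharp. For $x^d+y^d+z^d=0$ with $d\geq6$, one can take $Z=(d-1)E$, which
gives $r=d(d-1)(3d-4)$, while the Milnor number is $(d-1)^3$. For $b_2^+$ in particular, the
estimates through $p_g$ in \cite{BNP} are better in this example.
\end{remark}

\section{Finiteness of Milnor fillings}\label{sec:finite}

We keep the notation of Section~\ref{sec:bounds}, and we regard $g$ as a branched covering map on
each fiber of $f\colon W\to D$. We will see that the motion of its branch points is modeled by a
polynomial of bounded degree, and that this motion determines the vanishing cycles up to finitely
many choices.

\subsection{The discriminant}
The points $p_i(x,t)$ are defined for all small $t$, since their construction did not use the
nondegeneracy of the critical points of $f$. Put
\[
\Delta_t(x,y)=\prod_{i=1}^r\big(y-g(p_i(x,t))\big),
\]
and let $\delta(x,t)$ be the discriminant of this polynomial in $y$. The coefficients of
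$\Delta_t$ are holomorphic in $x\in D$ for each $t$, and holomorphic in $(x,t)$ for $x$ near
$\partial D$. By Cauchy's formula, they are holomorphic in $(x,t)$ near the origin.

\begin{lemma}\label{lem:disc}
For generic $g$, the function $\delta(x,0)$ vanishes at $x=0$ to order at most $2r^2$.
\end{lemma}

\begin{proof}
We use the notation of the proof of Lemma~\ref{lem:polar}. The restriction of $J$ to $E$ depends
linearly on that of $\gamma$, which lies in a finite-dimensional space. Neither linear system has
base points. By Bertini's theorem, for generic $g$ both restrictions have only simple zeros, all at
smooth points of $E\cup C$. At a point $p\in P\cap E_v$ we have $\gamma_w(p)=0$, and hence
$\gamma(p)\neq0$. The branch of $P$ through $p$ is transverse to $E$, so it is parametrized by $u$,
and on it
\[
f=u^a,\qquad g=\gamma(p)\,u^{a+1}+O(u^{a+2}),\qquad a=a_v .
\]
This branch contributes $a$ roots of $\Delta_0$. Their leading terms are
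$\gamma(p)\,x\cdot x^{1/a}$, one for each determination of $x^{1/a}$.

We claim that all $r$ leading terms are distinct. Different curves $E_v$ give different exponents.
For two points $p\neq p'$ of $P\cap E_v$, a coincidence would mean that
\[
\gamma_w(p)=\gamma_w(p')=0,\qquad \gamma(p)^a=\gamma(p')^a .
\]
By Lemma~\ref{lem:jets}, these equations impose three independent conditions on $g$, while the pair
$(p,p')$ moves in two dimensions. So they have no solution for generic $g$, which proves the claim.
Each difference of two roots therefore has order between $1$ and $2$ in $x$, and $\delta(x,0)$ is,
up to sign, a product of $r(r-1)$ such differences.
\end{proof}

From now on $g$ is generic in this sense.

\subsection{Polynomial models}
Consider a monic polynomial of degree $r$ in $y$, with coefficients holomorphic on a closed disc
$D$, whose discriminant has a zero set $\Sigma$ disjoint from $\partial D$. Its roots define a map
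from $D\setminus\Sigma$ to the space $\Conf_r(\CC)$ of $r$-element subsets of $\CC$. We say that two
such polynomials have the same \emph{braid type} if these maps become homotopic after an
orientation-preserving homeomorphism between the pairs $(D,\Sigma)$.

\begin{lemma}\label{lem:braid}
There is a finite list of braid types, depending only on $r$, that contains the braid type of
$\Delta_t$ whenever $D$ is small enough and $t$ is small enough relative to $D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disc}, we can apply Weierstrass division by $\delta^2$ to the coefficients of
$\Delta_t$. This gives
\[
\Delta_t=\Delta'_t+\delta^2R,
\]
where $R$ has degree less than $r$ in $y$, and $\Delta'_t$ is monic of degree $r$ in $y$ and is a
\emph{polynomial} of degree less than $4r^2$ in $x$. The discriminant is a polynomial in the
coefficients. So the discriminant of $\Delta_t-s\delta^2R$ has the form $\delta\,(1+\delta G)$,
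where $G(x,t,s)$ is holomorphic in $(x,t)$ and polynomial in $s$. Since $\delta(0,0)=0$, the second
factor has no zeros for $s\in[0,1]$ once $D$ and $t$ are small. Thus $\Sigma$ does not depend on
$s$, and $\Delta_t$ has the same braid type as $\Delta'_t$.

Rescale $x$ so that $D$ is the unit disc. Among the polynomials that are monic of degree $r$ in $y$
and of degree less than $4r^2$ in $x$, consider those whose discriminant has no zero on
$\partial D$ and exactly $j$ distinct zeros in $D$. They form a real semialgebraic set, which has
finitely many path components \cite[Chapter 2]{BCR}. Along a path in this set the zeros in $D$ move
continuously. They neither split nor collide, because their number is constant. By isotopy
extension, the braid type is constant along the path. Since $j\leq2r^2$ for $\Delta'_t$, the lemma
follows.
\end{proof}

\subsection{The vanishing cycles}
It remains to recover $W$ from the braid type.

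\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The minimal resolution is determined by $\Gamma$, so we only need to treat Milnor fibers. Since $P$
avoids $C$, we have $\gamma\neq0$ at the points of $C\cap E$. Hence $g|_C$ has degree
$m=-Z\cdot(Z+E)$, which depends only on $\Gamma$. Choose a small closed disc $D'$ about $0$ in the
$y$-line, so that the part of $C\cap B$ outside $g^{-1}(D')$ is a collar of its boundary. Take $D$,
and then $t$, so small that Lemma~\ref{lem:braid} applies, that the roots of $\Delta_t$ lie in the
interior of $D'$, and that this collar persists in all the fibers of $f\colon W\to D$. Removing the
collars does not change the Lefschetz fibration. We obtain a map
\[
(f,g)\colon W\to D\times D'
\]
that is an $m$-fold covering branched along $\{\Delta_t=0\}$.

Let $\Sigma\subset D$ be the zero set of $\delta(\cdot,t)$. It contains the critical values of $f$.
Indeed, a critical point lies on $P_t$ and is a singular point of its fiber, so it occurs at least
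twice among the $p_i(x,t)$. Thus $f$ restricts to a surface bundle over $D\setminus\Sigma$.

Over $D\setminus\Sigma$, the braid type determines the pair
$\big((D\setminus\Sigma)\times D',\{\Delta_t=0\}\big)$ up to a fiber-preserving homeomorphism. The
complement of the branch curve in this product has finitely generated fundamental group. So it has
finitely many $m$-fold coverings, and each of them has a unique completion to a branched covering.
By Lemma~\ref{lem:braid}, our surface bundles therefore fall into finitely many oriented
topological types, as $(X,0)$ and its smoothing vary.

Fix one type, with fiber $F$, and fix arcs from a base point to the points of $\Sigma$ that are
disjoint except at the base point. The bundle determines the monodromy around each point of
$\Sigma$, as a mapping class of $F$ with isotopies allowed to move $\partial F$. This monodromy is
trivial at a regular value of $f$, and it is the Dehn twist about the vanishing cycle at a critical
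value. A Dehn twist determines its curve up to isotopy, unless the curve bounds a disc or is
parallel to a boundary component \cite[Chapter 3]{FM}, and there are finitely many such curves up to
isotopy. So there are finitely many possibilities for the ordered collection of vanishing cycles.
This collection determines the handle decomposition of $W$, and hence its oriented diffeomorphism
type \cite[Section 8.2]{GS}.
\end{proof}

\end{document}
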